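\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gen}{\mathfrak{g}}
\newcommand{\T}{\mathcal{T}_{\gen}(S)}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\FN}{\mathrm{FN}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\db}{\partial_{\bar s}}
\newcommand\blfootnote[1]{\begingroup\renewcommand\thefootnote{}\footnote{#1}\addtocounter{footnote}{-1}\endgroup}

\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{thm}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
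\numberwithin{equation}{section}

\title{On constant mean curvature immersions of surfaces into hyperbolic 3-manifolds beyond the critical value 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A constant mean curvature (CMC) $c$-immersion of a closed surface $S$ of genus $\gen\geq2$ into a hyperbolic 3-manifold determines a conformal structure $X$ and a holomorphic quadratic differential $\alpha$ on $X$, its Hopf differential. For $|c|<1$ only a bounded set of differentials occurs on each $X$, and the immersions are parametrized instead by the tangent bundle of Teichm\"uller space \cite{GU,HLT}. That approach was carried up to the critical value $|c|=1$ in \cite{Tar,TT1,TT2}.

Here we treat the range $|c|>1$ and determine all the pairs $(X,\alpha)$ which occur. Theorem \ref{thm1} states that, for every $|c|>1$ and every $X$, each $\alpha\neq0$ is the Hopf differential of infinitely many (CMC) $c$-immersions, with unbounded area. The differential $\alpha=0$ never occurs. Equivalently, the elliptic sinh-Gordon equation associated with any nonzero holomorphic quadratic differential has infinitely many global solutions. No smallness, symmetry or genericity is assumed. The same conclusion follows for equivariant minimal surfaces in $\mathbb S^3$ and equivariant (CMC) surfaces in $\R^3$.

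The solutions come from holomorphic discs in the character variety, which we construct from monodromies of complex projective structures with large Schwarzian derivative.
\end{abstract}

\section{Introduction}

\blfootnote{MSC: 53A10, 53C42, 35J61, 30F60, 34M60. Keywords: CMC immersions, Gauss-Codazzi equations, sinh-Gordon equation, projective structures, Jenkins-Strebel differentials.}

Let $S$ be a closed oriented surface of genus $\gen\geq2$, with Teichm\"uller space $\T$. For $X\in\T$ we write $g_X$ for the hyperbolic metric and $C_2(X)$ for the space of holomorphic quadratic differentials. The pairs $(X,\alpha)$ with $\alpha\in C_2(X)$ form the cotangent bundle of $\T$. Our aim is to find, for $|c|>1$, all the pairs which come from an immersion of $S$ with constant mean curvature (CMC) $c$ into a hyperbolic 3-manifold. As in \cite{Uh,GU,TT1}, the 3-manifold need not be complete.

In a holomorphic coordinate, the two fundamental forms of such an immersion are
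$$g=r^2|dz|^2,\qquad II=\alpha+c\,g+\bar\alpha,\qquad \alpha=\alpha(z)\,dz^2 .$$
The Codazzi equation says that the \emph{Hopf differential} $\alpha$ belongs to $C_2(X)$. With $\|\alpha\|_g=|\alpha(z)|r^{-2}$, the Gauss equation is
\begin{equation}\label{gauss}
K_g=c^2-1-4\|\alpha\|_g^2 .
\end{equation}
For $g=e^ug_X$, with norm and Laplacian taken with respect to $g_X$, it becomes
\begin{equation}\label{gaussu}
-\Delta u=2+2(c^2-1)e^{u}-8\|\alpha\|^2e^{-u}\quad\text{in }X .
\end{equation}
Conversely, every solution determines a (CMC) $c$-immersion of $X$ into a germ of hyperbolic 3-manifold, see \cite{Uh,Taubes}. If $A(g)$ is the area, the Gauss-Bonnet theorem gives
\begin{equation}\label{GB}
4\int_X\|\alpha\|_g^2\,dA_g=4\pi(\gen-1)+(c^2-1)A(g).
\end{equation}

For $|c|<1$, \eqref{GB} and the Cauchy-Schwarz inequality yield
$$\int_X|\alpha|\leq\frac{\pi(\gen-1)}{\sqrt{1-c^2}} .$$
So large differentials do not occur; see \cite{Uh,HL} for the structure of the solution set. Goncalves and Uhlenbeck therefore proposed to prescribe the Dolbeault class $[\beta]$ of the Beltrami differential $\beta=\bar\alpha/g$, which is a tangent vector to $\T$ at $X$.

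\begin{thmx}[\cite{GU,HLT}]
If $|c|<1$, then every pair $(X,[\beta])$ comes from exactly one (CMC) $c$-immersion.
\end{thmx}

At the critical value $|c|=1$, that of Bryant's surfaces \cite{Br}, the immersions can be lost through blow-up. Building on \cite{Tar}, Tarantello and Trapani \cite{TT1} controlled this phenomenon in genus two and three, by means of the Weierstrass points and of a secant variety. Later they treated every genus.

\begin{thmx}[\cite{TT2}]
If $|c|=1$, then every nonzero class $[\beta]$ whose projective image avoids a certain subvariety of codimension at least $\gen-1$ comes from exactly one (CMC) $c$-immersion.
\end{thmx}

The range $|c|>1$ is singled out in \cite{GU} and \cite{TT1} as a difficult open case. The convexity behind Theorem A is lost there, and so is its conclusion. Indeed, the Teichm\"uller norm $\|[\beta]\|_T=\sup_{\varphi\in C_2(X)\setminus\{0\}}|\int\beta\varphi|/\int|\varphi|$ can be tested with $\varphi=\alpha$, and \eqref{GB} gives
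\begin{equation}\label{teich}
\|[\beta]\|_T^2\geq\frac1{A(g)}\int_X\|\alpha\|_g^2\,dA_g>\frac{c^2-1}{4}.
\end{equation}
Thus a whole ball of classes is now omitted. We prove that, in exchange, the restriction on the Hopf differential disappears.

\begin{thm}\label{thm1}
Let $\gen\geq2$, $|c|>1$, $X\in\T$ and $\alpha\in C_2(X)$. Equation \eqref{gaussu} has a solution if and only if $\alpha\neq0$. In that case it has a sequence of smooth solutions $u_j$ with
$$\int_Xe^{u_j}\,dA\to+\infty .$$
Hence $X$ admits infinitely many (CMC) $c$-immersions with Hopf differential $\alpha$ into (germs of) hyperbolic 3-manifolds.
\end{thm}

The Gauss equation in a space form of curvature $K_0$ involves only $K_0+c^2$. So the result is not confined to hyperbolic geometry.

\begin{thm}\label{thm2}
Let $M$ be the simply connected 3-dimensional space form of curvature $K_0$, and let $K_0+c^2>0$. For every $X\in\T$ and $\alpha\in C_2(X)\setminus\{0\}$ there are infinitely many noncongruent conformal immersions $\widetilde X\to M$ with mean curvature $c$ and Hopf differential $\alpha$, each equivariant under a representation of $\pi_1(S)$ by isometries of $M$.
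\end{thm}

This covers minimal surfaces in $\mathbb S^3$, and surfaces with nonzero constant mean curvature in $\R^3$.

For $|c|>1$, \eqref{gaussu} is the elliptic sinh-Gordon equation. On tori its solutions are described by spectral curves \cite{Hi,Bo}. In higher genus, variational methods apply to its mean field version, see \cite{BJMR}. There one prescribes the integrals of the two exponential terms, and the resulting value of $c$ is not controlled. Loop group methods have produced families of examples with symmetries, see \cite{HHT}. We know of no earlier existence result for arbitrary $X$, $\alpha$ and $c$.

Our starting point is the known description of (CMC) surfaces by families of flat connections depending on a parameter $\lambda$, see \cite{Hi,DPW,BHR}. It reduces the problem to finding a holomorphic map from the punctured unit disc to the $SL(2,\C)$ character variety. This map must be unitary on the boundary and have a singularity at $\lambda=0$ dictated by $(X,\alpha)$. We start from the monodromy of
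$$\psi''=(R^2q_0+\lambda^{-1}\alpha)\psi ,$$
where $q_0$ is a Jenkins-Strebel differential and $R$ is large. This family has the right singularity, but it is far from unitary. We correct it by twisting along the closed trajectories of $q_0$ by a power of $\lambda$ of order $R/\log R$. Three facts make this possible.
\begin{enumerate}
\item For large $R$ the monodromy is \emph{exactly} periodic in suitable corrected period coordinates (Lemma \ref{periodic}).
\item Modulo these periods, the twist can be undone away from the boundary of the disc (Lemma \ref{twist}). This leaves a small $\bar\partial$-problem.
\item The boundary condition imposes an arithmetic condition on $R$ and on the twist, which holds infinitely often (Lemma \ref{arith}).
\end{enumerate}

The first fact is a version of $2\pi$-grafting, for which see \cite{Du,Ba}, although our proof is algebraic. The asymptotic relation between Fenchel-Nielsen coordinates and Strebel periods is familiar from WKB analysis \cite{HN,HK}, and we prove the estimate that we need. Projective structures were used by S.~Heller \cite{He} to construct families of flat connections with a different reality condition.

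We do not classify the solutions of \eqref{gaussu}. We also leave open whether every class with $4\|[\beta]\|_T^2>c^2-1$ occurs.

\section{Preliminaries}\label{prelim}

Set $n=3(\gen-1)$. Replacing $(g,\alpha)$ by $(\frac{c^2-1}{4}g,\frac{\sqrt{c^2-1}}{2}\alpha)$ turns \eqref{gauss} into $K_g=4-4\|\alpha\|_g^2$, that is,
\begin{equation}\label{norm}
(\log r)_{z\bar z}+r^2-|\alpha(z)|^2r^{-2}=0 .
\end{equation}
From now on we fix $X$ and $\alpha\neq0$, and we study \eqref{norm}.

\subsection{Projective structures and periods}

Let $\M$ be the space of conjugacy classes of irreducible representations $\pi_1(S)\to SL(2,\C)$, or equivalently of irreducible flat $SL(2,\C)$-bundles. It is a smooth Zariski open subset of an affine variety and has dimension $2n$. We embed it in a Euclidean space by finitely many trace functions. The unitary classes form a subset $\M_U$.

Let $\Q\to\T$ be the vector bundle with fibres $C_2(X')$. Write $X=\mathbb H/\Gamma$. Simultaneous uniformization of $X'$ and $\overline X$ presents $X'$ as $\Omega'/\Gamma'$, where $\Omega'\subset\C$ and the quasi-Fuchsian group $\Gamma'$ depends holomorphically on $X'$. We fix a lift of $\Gamma$ to $SL(2,\C)$ and extend it to all $\Gamma'$ by continuity.

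For $y=(X',q)\in\Q$, the solutions of $\psi''=q\psi$ on $\Omega'$, regarded as $(-\frac12)$-differentials, form a flat $SL(2,\C)$-bundle over $S$ whose volume form is the Wronskian. This bundle is irreducible, and it defines a holomorphic map $\hol:\Q\to\M$, see \cite{Du}. For $R>0$ we put
$$\hol_R(X',q)=\hol(X',R^2q).$$

Let $\Q^0\subset\Q$ be the set where $q$ has simple zeros. For $y\in\Q^0$ let $\Sigma_y$ be the double cover of $X'$ on which $\sqrt q$ is a holomorphic 1-form. Let $V_y$ be the part of $H^1(\Sigma_y,\C)$ which is odd under the sheet involution, and let $\Lambda_y\subset V_y$ be the lattice of integral classes. Then $\dim V_y=2n$. We identify these spaces for nearby points $y$ and drop the subscript. The period map
$$Z(y)=[\sqrt q\,]\in V$$
is a local biholomorphism \cite{Ve}. Along a fibre of $\Q$ we have $dZ(\varphi)=[\varphi/2\sqrt q\,]$. The forms $\varphi/\sqrt q$, with $\varphi\in C_2(X')$, are exactly the odd holomorphic 1-forms on $\Sigma_y$.

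\subsection{A Jenkins-Strebel differential}

We say that $q\in C_2(X)$ is \emph{of pants type} if two conditions hold. First, the regular level curves of $\re\int\sqrt q$ are closed and fill $n$ cylinders, whose core curves $C_1,\dots,C_n$ cut $S$ into pairs of pants. Second, the singular level in each pair of pants is a theta graph, consisting of two simple zeros joined by three edges.

For such a $q$, mark one zero in each pair of pants. Let $b_i$ be a straight segment which crosses the $i$-th cylinder and joins the marked zeros on its two sides. For $v\in V$, let $v_a\in\C^n$ be the vector of periods of $v$ on lifts of the $C_i$. Let $v_b\in\C^n$ be half the vector of its periods on the closed lifts of the $b_i$. We choose orientations so that $-iZ_a$ is the vector of circumferences and $\re Z_b$ is the vector of heights of the cylinders.

The lifts of the $C_i$ are disjoint, and the lift of $b_i$ crosses only those of $C_i$. Hence $v\mapsto(v_a,v_b)$ is an isomorphism $V\to\C^{2n}$, defined over $\mathbb Q$. For $k\in\C^n$ we denote by $\hat k\in V$ the class with $\hat k_a=0$ and $\hat k_b=k$.

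By the Riemann bilinear relations, an odd holomorphic form vanishes if its $a$-periods vanish, or if all its periods are imaginary. Thus $dZ_a:C_2(X)\to\C^n$ and $\re dZ:C_2(X)\to\R^{2n}$ are isomorphisms. Consequently there is an invertible real matrix $H$ such that
\begin{equation}\label{H}
\varphi\in C_2(X),\quad dZ_a(\varphi)=i\vartheta,\quad\vartheta\in\R^n\quad\Longrightarrow\quad\re dZ_b(\varphi)=H\vartheta .
\end{equation}

\begin{lemma}\label{strebel}
There is a differential $q_0\in C_2(X)$ of pants type which has no zero in common with $\alpha$.
\end{lemma}

\begin{proof}
By \cite{HM}, the map which sends $q$ to the foliation $|\re\sqrt q\,|$ is a homeomorphism from $C_2(X)$ onto the space of measured foliations. In particular, every pants decomposition with positive heights is realized by a differential. The singular level in a pair of pants is a theta graph exactly when the three circumferences satisfy the strict triangle inequalities.

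Take any pants decomposition $C_1',\dots,C_n'$. Weighted simple closed curves are dense among measured foliations \cite{FLP}. So there is a simple closed curve $D$ whose intersection numbers $i(D,C_i')$ satisfy these inequalities in every pair of pants. Let $T_D$ be the Dehn twist, and let $q_m$ have core curves $T_D^mC_i'$ and heights $1/m$. Since $T_D^mC_i'/m\to i(D,C_i')D$, the $q_m$ converge to a differential $q_\infty$ with a single cylinder, with core curve $D$.

The $i$-th circumference of $q_m$ is the intersection number of $T_D^mC'_i$ with $|\im\sqrt{q_m}|$. Divided by $m$, it tends to $i(D,C_i')$ times the circumference of $q_\infty$. Hence $q_m$ is of pants type for large $m$.

The periods of the edges of the theta graphs are real linear combinations of the entries of $Z_a$. So all nearby $q\in C_2(X)$ with $\re Z_a(q)=0$ are of pants type. As $Z_a$ is a local holomorphic chart of $C_2(X)$, these $q$ are not contained in a finite union of complex hyperplanes. Since $C_2(X)$ has no base points, the lemma follows.
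\end{proof}

We fix such a $q_0$. The symbols $C_i$, $b_i$ and $H$ will refer to it, and $h_0\in\R_{>0}^n$ is its vector of heights.

\subsection{Fenchel-Nielsen coordinates}

Let $p\in(\C/2\pi\Z)^n$ be close to $(\frac\pi2,\dots,\frac\pi2)$, and let $\tau\in\C^n$. Consider one pair of pants. Orient its boundary curves so that it lies on their right, and join them to the marked zero by the halves of the $b_i$. Number them so that the monodromies of a flat bundle satisfy $M_1M_2M_3=I$. Write $p_1,p_2,p_3$ for the corresponding entries of $p$. Up to conjugation, there is exactly one such triple in $SL(2,\C)$ equipped with vectors $\psi_1,\psi_2,\psi_3$ satisfying
\begin{equation}\label{frame}
M_j\psi_j=e^{ip_j}\psi_j,\qquad\det(\psi_1,\psi_2)=\det(\psi_2,\psi_3)=\det(\psi_3,\psi_1)=1 .
\end{equation}
It is written down in Appendix 1.

Each $C_i$ thus receives two vectors $\psi_i^+$ and $\psi_i^-$, one from each side. The two sides orient $C_i$ in opposite ways. So there is exactly one way to glue the flat bundles along $C_i$ with
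$$\det(\psi_i^+,\psi_i^-)=e^{-\tau_i}.$$
We call the resulting flat bundle $\FN(p,\tau)$. It depends on $\tau$ only modulo $2\pi i\Z^n$. The next lemma is proved in Appendix 1.

\begin{lemma}\label{FN}
The map $\FN$ is a local biholomorphism into $\M$. There is a holomorphic map $f$ from a neighbourhood of $(\frac\pi2,\dots,\frac\pi2)$ to $\C^n$, real at real points, such that
$$\im p=0,\quad\re\tau=f(p)\quad\Longrightarrow\quad\FN(p,\tau)\in\M_U .$$
Moreover, $H-Df(p_*)$ is invertible for some real points $p_*$ arbitrarily close to $(\frac\pi2,\dots,\frac\pi2)$.
\end{lemma}

We fix such a point $p_*$.

\subsection{The pencil spanned by $q_0$ and $\alpha$}

Put $y_0(s)=(X,q_0+s\alpha)$ for $s\in\C$. The set $\D$ of values $s$ with $y_0(s)\notin\Q^0$ is finite and does not contain $0$. Over $\C\setminus\D$ we have the local systems $V_s$ and $\Lambda_s$. The following is proved in Appendix 3.

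\begin{lemma}\label{twist}
For every $v$ in a subgroup of finite index of $\Lambda_0$, there is a smooth section of the bundle $V_s/2\pi i\Lambda_s$ over $\C\setminus(\D\cup\{0\})$ which equals $v\log s$ near $0$ and vanishes near $\D$ and near $\infty$.
\end{lemma}

\section{Holomorphic discs and the statement of the main results}

The following objects will replace the solutions of \eqref{norm}.

\begin{definition}
An $\alpha$-\emph{disc} is a continuous map $\rho:\{0<|\lambda|\leq1\}\to\M$, holomorphic in the interior, such that:
\begin{enumerate}
\item[(i)] $\rho(\lambda)\in\M_U$ for $|\lambda|=1$;
\item[(ii)] for small $|\lambda|$ we have $\rho(\lambda)=\hol(X_\lambda,\lambda^{-1}\alpha_\lambda)$, where $\lambda\mapsto(X_\lambda,\alpha_\lambda)\in\Q$ is holomorphic near $0$ and takes the value $(X,\alpha)$ at $0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{disc}
Every $\alpha$-disc $\rho$ yields a smooth conformal metric $g=r^2|dz|^2$ on $X$ which satisfies \eqref{norm}. The boundary loop of $\rho$ is real analytic. Its length is at most $C\sqrt{A(g)}$, where $C$ does not depend on $\rho$.
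\end{proposition}

This is an application of the loop group method of \cite{DPW}, and we give the proof in Appendix 2. Our main work is to establish the following.

\begin{thm}\label{thm3}
For every $X\in\T$ and every $\alpha\in C_2(X)\setminus\{0\}$ there is a sequence of $\alpha$-discs whose boundary loops have lengths tending to infinity.
\end{thm}

\section{Asymptotics}\label{asym}

In this section we describe $\hol_R$ for large $R$. The point $y$ ranges over a compact subset of $\Q^0$, and all estimates are uniform in $y$.

Away from the zeros of $q$, set $w=\int\sqrt q$ and $\psi=(dw/dz)^{-1/2}\chi$. This substitution preserves Wronskians. It turns $\psi''=R^2q\psi$ into $\chi_{ww}=(R^2+P)\chi$, where $P$ is a multiple of the Schwarzian derivative of $z$ with respect to $w$. Thus $P$ is a single-valued holomorphic function on the complement of the zeros in $X'$, and it does not depend on $R$. Writing $\chi_w/\chi=R+m$, we get
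\begin{equation}\label{ric}
m_w+2Rm+m^2=P .
\end{equation}

We call a smooth path in $\Sigma_y$ \emph{increasing} if it avoids the branch points and $\re\dot w>0$ along it. On such a path \eqref{ric} reads
$$m(t)=e^{-2R(w(t)-w(0))}m(0)+\int_0^te^{-2R(w(t)-w(t'))}(P-m^2)\,\dot w\,dt' ,$$
and the integral operator has norm $O(R^{-1})$ on bounded functions. The contraction principle gives two facts.
\begin{enumerate}
\item[(W1)] If $m(0)=O(R^{-1})$, then $m=O(R^{-1})$ along the whole path.
\item[(W2)] On a closed increasing curve, \eqref{ric} has a periodic solution $m=O(R^{-1})$.
\end{enumerate}

\subsection{The case of increasing curves}

We call an open set $U\Subset\Q^0$ \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item[(a)] $Z$ is a biholomorphism of a neighbourhood of $\overline U$ onto its image, and $Z(U)=B'+iB''$. Here $B',B''\subset\Lambda\otimes\R$, the set $B'$ is convex, and $B''$ is a cube with edges parallel to a basis of $\Lambda$.
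\item[(b)] There are free homotopy classes $\gamma_1,\dots,\gamma_{2n}$ of closed curves on $\Sigma$ whose periods form a basis of $V^*$, and which have increasing representatives for every $y\in\overline U$.
\end{enumerate}

Stretching the flat structure of $q_0$ in the real direction gives a path $\mathcal I\subset\Q^0$ which starts at $y_0(0)$ and has periods $Z(y_0(0))-t\hat h_0$, for $0\leq t\leq\frac12$.

\begin{lemma}\label{adm}
Every point of $\Q^0$ has arbitrarily small admissible neighbourhoods, and so does $\mathcal I$.
\end{lemma}

\begin{proof}
On $\Sigma_y$ choose a direction close to the positive real one which has no saddle connection. The straight-line flow in this direction is minimal. Take a short segment which avoids the branch points and on which $\re w$ is constant. The first return trajectories to this segment, closed up along it, generate $H_1(\Sigma_y,\Z)$, see \cite{Zo}. Each of these loops can be made increasing by tilting its closing segment slightly. We select $2n$ of them to obtain (b) at $y$. They remain increasing under small deformations of $y$, and under stretching in the real direction. Finally, $Z$ is a local biholomorphism which maps $\mathcal I$ injectively onto a real segment. This gives (a).
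\end{proof}

The next lemma is the key to the construction.

\begin{lemma}\label{periodic}
Let $U$ be admissible. There is an integer $N_0\geq1$ with the following property. For all large $R$, the map $\hol_R$ is a local biholomorphism on $U$, and there is a holomorphic map $\Theta=Z+O(R^{-2}):U\to V$ such that, for $y,y'\in U$ and $v\in\Lambda$:
\begin{enumerate}
\item[(i)] if $v\in N_0\Lambda$ and $\Theta(y')-\Theta(y)=2\pi iv/R$, then $\hol_R(y')=\hol_R(y)$;
\item[(ii)] if $\hol_R(y')=\hol_R(y)$ and $Z(y')-Z(y)=2\pi iv/R+O(R^{-2})$, then $\Theta(y')-\Theta(y)=2\pi iv/R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Properties (a) and (b) persist on slightly larger sets, on which we work. By (W2) there is a solution which is multiplied along $\gamma_j$ by $\pm\exp(RZ(\gamma_j)+O(R^{-1}))$. The sign comes from the continuation of $(dw/dz)^{-1/2}$ and is constant on $U$. Hence there is a holomorphic map $\Theta=Z+O(R^{-2})$ with
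\begin{equation}\label{cosh}
\tr\hol_R(y)(\gamma_j)=\pm2\cosh\big(R\,\Theta(y)(\gamma_j)\big),\qquad\re\Theta(y)(\gamma_j)>0 .
\end{equation}
In the situation of (ii), \eqref{cosh} shows that $R(\Theta(y')-\Theta(y))(\gamma_j)\in2\pi i\Z$. This number differs from $2\pi iv(\gamma_j)$ by $O(R^{-1})$, so the two are equal. This proves (ii).

By the Cauchy estimates and convexity, $\Theta$ is injective, and $\Theta^{-1}$ is defined on a fixed set $B\supset\Theta(U)$ of the form described in (a). Put $\Phi=\hol_R\circ\Theta^{-1}:B\to\M$, and consider the regular map
$$\mathsf T=(\tr\gamma_1,\dots,\tr\gamma_{2n}):\M\to\C^{2n}.$$
By \eqref{cosh}, $\mathsf T\circ\Phi$ has invertible differential. As $\dim\M=2n$, the same is true of $\Phi$, and of $\mathsf T$ at the points of $\Phi(B)$.

By B\'ezout's theorem there is an integer $d$, independent of $R$, which bounds the number of isolated points in any fibre of $\mathsf T$. Fix $\theta_*\in B$ and a vector $v$ of the basis of $\Lambda$ in (a). For large $R$, the $d+1$ points
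$$\Phi(\theta_*+2\pi ijv/R),\qquad0\leq j\leq d,$$
are defined, and they are isolated points of one fibre of $\mathsf T$. So two of them coincide, say those with indices $j<j'$.

The maps $\theta\mapsto\Phi(\theta+2\pi ijv/R)$ and $\theta\mapsto\Phi(\theta+2\pi ij'v/R)$ agree at $\theta_*$ and have the same composition with $\mathsf T$. Since $\mathsf T$ is injective near their common value, they agree near $\theta_*$. By analytic continuation in the convex set $B$, the vector $2\pi i(j'-j)v/R$ is a period of $\Phi$. Hence so is $2\pi i\,d!\,v/R$.

Two points of $B$ which differ by an element of $2\pi i\,d!\,\Lambda/R$ are joined inside $B$ by steps of this kind, because $B''$ is a cube. This proves (i) with $N_0=d!$.
\end{proof}

\subsection{The case of the curves $C_i$}

We fix an admissible neighbourhood $U_0$ of $\mathcal I$. We take it so small that the cylinders, the segments $b_i$ and the increasing paths used below persist on $\overline U_0$.

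\begin{lemma}\label{thin}
There are $\theta_0\in\{0,\pi\}^n$ and $\delta_0>0$ with the following property. For large $R$, let $\mathcal N$ be a component of the set
$$\{y\in U_0:\ -iRZ_a(y)+\theta_0\text{ is within }\delta_0\text{ of }p_*\text{ modulo }2\pi\}.$$
Then there are a holomorphic map $\Xi=Z+O(R^{-2}):\mathcal N\to V$ and a constant $\theta_1\in\R^n$ such that
\begin{equation}\label{ptau}
\hol_R(y)=\FN(p(y),\tau(y)),\qquad p=-iR\,\Xi_a+\theta_0,\qquad\tau=R\,\Xi_b+i\theta_1 .
\end{equation}
\end{lemma}

\begin{proof}
Represent $C_i$ by the closed geodesic in the middle of its cylinder, and let $x_i$ be its intersection with $b_i$. For each side of $C_i$ use the branch of $w$ whose real part increases towards that side. With the orientation belonging to that side, $C_i$ is given by $w=w(0)+tZ_{a,i}$, for $0\leq t\leq1$.

On $\mathcal N$ the real part of $RZ_{a,i}$ is bounded and $e^{2RZ_{a,i}}$ is close to $-1$. So the operator $\partial_w+2R$ on periodic functions along $C_i$ has an inverse which is bounded in the supremum norm, uniformly in $R$. Putting $m=P/2R+m_1$ in \eqref{ric}, we get
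$$(\partial_w+2R)m_1=-P_w/2R-m^2 .$$
By contraction, there is a periodic solution $m=O(R^{-1})$.

We obtain two eigenvectors $\tilde\psi_i^\pm$ of the monodromy, one for each side. Each has multiplier $\pm\exp(RZ_{a,i}+O(R^{-1}))$ for the orientation of its own side. The sign is the same for both and is independent of $y$ and $R$. We write it as $e^{i\theta_{0,i}}$, and we write the multiplier as $e^{ip_i}$. This gives the asserted form of $p$.

Normalize the eigenvectors by $\chi(x_i)=(2R)^{-1/2}$. Below, $\doteq$ means equality up to a factor of the form $e^{O(1/R)}$ and a constant factor of modulus one. Then
$$\det(\tilde\psi_i^+,\tilde\psi_i^-)\doteq1 .$$

Now consider one pair of pants, with boundary curves numbered $1,2,3$. Let $I_j$ be the integral of $\sqrt q$ along the half segment from $x_j$ to the marked zero, with $\re I_j>0$. The three half segments reach this zero through its three sectors. So there is an increasing path from $x_j$ to $x_l$ which follows two of them and passes beside the zero, and its period is $I_j+I_l$. Applying (W1) to $\tilde\psi_j$ along this path and computing the Wronskian at $x_l$, we find
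$$\det(\tilde\psi_j,\tilde\psi_l)\doteq e^{R(I_j+I_l)} .$$
Therefore the vectors normalized by \eqref{frame} are $\psi_j\doteq e^{-RI_j}\tilde\psi_j$.

The two half segments of $b_i$ have periods adding up to $Z_{b,i}$. Hence $\det(\psi_i^+,\psi_i^-)\doteq e^{-RZ_{b,i}}$, which gives the asserted form of $\tau$. Finally, the normalized vectors are determined by $\hol_R(y)$ up to one sign for each pair of pants, and $Z(\mathcal N)$ is convex. So $p$ and $\tau$ can be chosen holomorphic on $\mathcal N$, and \eqref{ptau} defines $\Xi$.
\end{proof}

\section{The proof of Theorem \ref{thm3}, Theorem \ref{thm1} and Theorem \ref{thm2}}

We trivialize the holomorphic vector bundle $\Q$ near $X$ and write its points as $(x,q)\in\C^n\times C_2(X)$, with $x=0$ corresponding to $X$. Thus $y_0(s)=(0,q_0+s\alpha)$. We shall set
$$s=\frac1{R^2\lambda},$$
so that the punctured disc becomes $\{|s|\geq R^{-2}\}$.

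Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$. For some integer $N_1\geq1$, Lemma \ref{twist} applies to all the vectors $N_1\hat e_i$. Call the resulting sections $\kappa_i$. We make the following choices.
\begin{itemize}
\item $\K\subset\C\setminus\D$ is a compact neighbourhood of $0$ and of the supports of the $\kappa_i$.
\item $s_0\in(0,1)$ is so small that, for $|s|\leq2s_0$, we have $s\in\K$, $\kappa_i=N_1\hat e_i\log s$, $y_0(s)\in U_0$, and $Z(y_0(s))-t\hat h_0\in Z(U_0)$ for $0\leq t\leq\frac12$.
\item $U_0,U_1,\dots,U_J$ are admissible sets which cover $y_0(\K)$, with maps $\Theta^l$ given by Lemma \ref{periodic}. The integer $N_0$ works for all of them, and $N=N_0N_1$.
\item $\{\chi_l\}$ is a smooth partition of unity on $\K$ with $y_0(\operatorname{supp}\chi_l)\subset U_l$, and $\chi_0=1$ for $|s|\leq s_0$.
\end{itemize}

For $\nu\in\C^n$ put $\kappa_\nu=N_1^{-1}\sum_i\nu_i\tilde\kappa_i$, where $\tilde\kappa_i$ is a local lift of $\kappa_i$ to $V_s$. We use a fixed finite family of local lifts. Near $0$ they give $\kappa_\nu=\hat\nu\log s$, with bounded argument, and outside $\K$ they give $\kappa_\nu=0$. Thus $\kappa_\nu=O(|\nu|)$ for $|s|\geq s_0$. We record that
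\begin{equation}\label{amb}
\text{if }R\nu\in N\Z^n,\text{ two determinations of }\kappa_\nu\text{ differ by an element of }2\pi iN_0\Lambda/R .
\end{equation}
The derivative $\eta_\nu=\db\kappa_\nu$ does not depend on the lifts. It is smooth, linear in $\nu$, and supported in $\K\cap\{|s|\geq2s_0\}$.

Finally, $\mathcal C$ denotes the Cauchy transform, so that $\db\mathcal CF=F$ and $\mathcal CF(\infty)=0$. If $F$ is supported in a disc of radius $\epsilon$, then $\|\mathcal CF\|_\infty\leq2\epsilon\|F\|_\infty$.

\subsection{The model problem}

For $y$ near $y_0(s)$ set
$$E_0(s,y)=-(dZ_y)^{-1}\eta_\nu(s).$$
This is holomorphic in $(y,\nu)$ and of size $O(|\nu|)$. For $(q,\nu)$ near $(q_0,0)$, the contraction principle gives a unique solution of
\begin{equation}\label{model}
y_*(s)=(0,q+s\alpha)+\mathcal C[E_0(\cdot,y_*)](s)
\end{equation}
which is uniformly close to $y_0(s)$. It is holomorphic in $(q,\nu)$, and also in $s$ for $|s|<2s_0$. Put
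$$W(q,\nu)=Z(y_*(0)),\qquad\text{so that }W(q,0)=Z(X,q).$$

Recall that $\re dZ$ is an isomorphism on $C_2(X)$. So for real $(h,\nu)$ near $(h_0,0)$ the equations
\begin{equation}\label{W}
\re W_a(q,\nu)=0,\qquad\re W_b(q,\nu)=h
\end{equation}
have a real analytic solution $q=q(h,\nu)$ near $q_0$. For this solution we write $W_a=iL(h,\nu)$. By \eqref{H}, we have $\partial_hL(h_0,0)=H^{-1}$.

\begin{lemma}\label{arith}
There are sequences $R\to+\infty$ and $k\in N\Z^n$ such that, with
\begin{equation}\label{hnu}
\nu=\frac kR,\qquad h=\frac{2k\log R+f(p_*)}{R},
\end{equation}
we have $h\to h_0$ and $RL(h,\nu)+\theta_0\to p_*$ in $(\R/2\pi\Z)^n$.
\end{lemma}

\begin{proof}
Write $\ell=\log R$, and choose $k_R\in N\Z^n$ at bounded distance from $Rh_0/2\ell$. Let $k=k_R+Nm$, with $m$ in a fixed finite subset of $\Z^n$. Then $h=h_0+O(\ell/R)$ and $\nu=h_0/2\ell+O(1/R)$. By Taylor's formula, the value of $RL(h,\nu)$ at $k$ exceeds its value at $k_R$ by
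$$N\,(2\ell\,\partial_hL+\partial_\nu L)(h_0,h_0/2\ell)\,m+O(\ell^2/R)=M(\ell)m+o(1).$$
Here $M(\ell)=2N\ell H^{-1}+M'$, and the matrix $M'$ does not depend on $R$.

For a nonzero row vector $\xi\in\Z^n$ we have $\xi H^{-1}\neq0$. So $\xi M(\ell)\in2\pi\Z^n$ for only countably many $\ell$. Choose $\ell_*$ outside all these countable sets. No nontrivial character of $(\R/2\pi\Z)^n$ vanishes on $M(\ell_*)\Z^n$, so this subgroup is dense. By recurrence of linear flows on tori, there is a sequence $\ell\to+\infty$ along which $M(\ell)\to M(\ell_*)$ entrywise modulo $2\pi$.

Given $\epsilon>0$, choose a finite set of vectors $m$ for which the points $M(\ell_*)m$ are $\epsilon$-dense. For all large $\ell$ in the sequence, one of them brings $RL+\theta_0$ within $2\epsilon$ of $p_*$. A diagonal argument completes the proof.
\end{proof}

From now on $(R,k)$ runs through this sequence, and $y_*$ is the solution of \eqref{model} with $q=q(h,\nu)$. In particular,
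\begin{equation}\label{nu}
2\nu\log R\to h_0,\qquad\sup_s|y_*(s)-y_0(s)|\to0 .
\end{equation}

\subsection{The twisted monodromy}

For a small fixed $\delta>0$ we now define maps
$$\Psi_s:\{y:|y-y_*(s)|<\delta/R\}\to\M,\qquad s\neq0,$$
which are holomorphic in $y$ and smooth in $s$.

If $|s|\leq2\delta/R$, then $RZ_a(y)=iRL+O(\delta)$ on this domain. By Lemma \ref{arith}, we can fix $\delta$ so that all these points $y$ lie in one set $\mathcal N$ of Lemma \ref{thin}, and satisfy its defining inequality with $\delta_0/2$ in place of $\delta_0$. We put
\begin{equation}\label{ends}
\Psi_s(y)=\begin{cases}\FN\big(p(y),\tau(y)+k\log s\big)&\text{if }|s|\leq\delta/R,\\ \hol_R(y)&\text{if }s\notin\K.\end{cases}
\end{equation}

For the remaining $s$ we interpolate between the corrected period coordinates. Let $\chi$ be a smooth function on $[1,2]$, with values in $[0,1]$, which equals $0$ near $1$ and $1$ near $2$. Set
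$$\Theta_s=\begin{cases}\sum_l\chi_l(s)\,\Theta^l&\text{if }|s|\geq2\delta/R,\\[2pt]
\chi(R|s|/\delta)\,\Theta^0+\big(1-\chi(R|s|/\delta)\big)\,\Xi&\text{if }\delta/R\leq|s|\leq2\delta/R.\end{cases}$$
In both cases $\Theta_s=Z+O(R^{-2})$. By the Cauchy estimates, $d\Theta_s-dZ$ is $O(R^{-2})$ in the first case and $O(R^{-1})$ in the second, on slightly smaller domains. So $\Theta_s$ is invertible there. Define $G_s$ and $\Psi_s$ by
\begin{equation}\label{G}
\Theta_s(G_s(y))=\Theta_s(y)+\kappa_\nu(s),\qquad\Psi_s=\hol_R\circ G_s .
\end{equation}

The point $G_s(y)$ exists for large $R$. For $|s|\geq s_0$ this holds because $\kappa_\nu\to0$. For $\delta/R\leq|s|\leq s_0$, \eqref{nu} gives $\kappa_\nu=\hat\nu\log s=-t\hat h_0+o(1)$ with $0\leq t\leq\frac12$, so $G_s(y)\in U_0$. Since $\hat\nu_a=0$, we also have $G_s(y)\in\mathcal N$ when $|s|\leq2\delta/R$.

\medskip
\noindent\underline{\textbf{Claim:}} $\Psi_s$ does not depend on the determination of $\kappa_\nu$.

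\smallskip
By \eqref{amb}, a second determination adds $2\pi iv/R$ with $v\in N_0\Lambda$. If $|s|\leq2\delta/R$, then $v$ is an integer multiple of $\hat k$. Let $y'=G_s(y)$ for the first determination. Choose one of the maps $\Theta^l$ which enter $\Theta_s$, or choose $\Xi$ if $|s|\leq2\delta/R$. Let $y''$ be the point at which this map exceeds its value at $y'$ by $2\pi iv/R$.

By Lemma \ref{periodic}(i), or by \eqref{ptau}, we have $\hol_R(y'')=\hol_R(y')$. By Lemma \ref{periodic}(ii), all the other maps which enter $\Theta_s$ increase by the same amount from $y'$ to $y''$. Hence so does $\Theta_s$. Therefore $y''=G_s(y)$ for the second determination, and the claim follows.
\medskip

Definitions \eqref{ends} and \eqref{G} fit together smoothly. Indeed, $\Theta_s=\Xi$ near $|s|=\delta/R$, and $\kappa_\nu=0$ near the boundary of $\K$.

Where \eqref{G} applies, $\Psi_s$ is a local biholomorphism, and we set
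$$E(s,y)=-(d_y\Psi_s)^{-1}\db\Psi_s(y).$$
Elsewhere $\Psi_s$ is holomorphic in $s$, and we set $E=0$. Then $E$ is smooth in $s$ and holomorphic in $y$, and
\begin{equation}\label{dbar}
\db y=E(s,y(s))\quad\Longrightarrow\quad s\mapsto\Psi_s(y(s))\text{ is holomorphic.}
\end{equation}
Differentiating \eqref{G}, we obtain
$$E(s,y)=-(d_y\Theta_s)^{-1}\big[\eta_\nu(s)+(\db\Theta_s)(y)-(\db\Theta_s)(G_s(y))\big].$$
The derivatives of the cutoff functions add up to zero. So in $\db\Theta_s$ they multiply only the differences $\Theta^l-Z$ and $\Xi-Z$. It follows that
\begin{equation}\label{err}
E-E_0=\begin{cases}O(R^{-2})&\text{on }\K\cap\{|s|\geq s_0\},\\ O(R^{-1})&\text{on }\{\delta/R\leq|s|\leq2\delta/R\},\\ 0&\text{elsewhere.}\end{cases}
\end{equation}

\subsection{The $\bar\partial$-problem}

Let $\mathcal H$ be the Banach space of maps $\zeta$ from the closed unit disc to $\C^n\times C_2(X)$ which are of class $C^{1/2}$, holomorphic in the interior, and vanish at $0$. Given $\varphi\in C_2(X)$ and $\zeta\in\mathcal H$, we look for $y=y_*+\xi/R$ on $\{|s|\geq R^{-2}\}$ with
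\begin{equation}\label{fix}
\xi(s)=(0,\varphi)+\zeta\Big(\frac1{R^2s}\Big)+R\,\mathcal C\big[E(\cdot,y_*+\xi/R)-E_0(\cdot,y_*)\big](s).
\end{equation}

The last term depends holomorphically on $\xi$ in the ball $\|\xi\|_\infty<\delta$ of continuous functions. The difference $E_0(\cdot,y_*+\xi/R)-E_0(\cdot,y_*)$ is $O(|\nu|/R)$. By \eqref{err} and the bound for $\mathcal C$, the last term of \eqref{fix} is therefore $O(|\nu|+R^{-1})=o(1)$. By the Cauchy estimates it is a contraction on a smaller ball. So for large $R$ and $|\varphi|+\|\zeta\|<\delta/2$ we obtain a solution
\begin{equation}\label{xi}
\xi=(0,\varphi)+\zeta+\varepsilon_R(\varphi,\zeta),\qquad\|\varepsilon_R\|_\infty\to0\text{ uniformly.}
\end{equation}
The term $\varepsilon_R$ is holomorphic in $(\varphi,\zeta)$. As a function of $s$, it extends holomorphically to $|s|<\delta/R$.

By \eqref{model} and \eqref{fix} we have $\db y=E(s,y)$ for $|s|>R^{-2}$, and $y$ is smooth there by elliptic regularity. By \eqref{dbar}, the map
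$$\rho(\lambda)=\Psi_s(y(s)),\qquad s=1/(R^2\lambda),$$
is holomorphic for $0<|\lambda|<1$. It is continuous up to $|\lambda|=1$.

Near $s=\infty$ we have $\Psi_s=\hol_R$. There $y(s)-(0,s\alpha)$ is holomorphic and bounded, and its $x$-component vanishes at $\infty$. Since $R^2s=\lambda^{-1}$, the map $\rho$ satisfies condition (ii) in the definition of an $\alpha$-disc, for every $(\varphi,\zeta)$.

\subsection{The boundary condition}

For $|\lambda|=1$ the first line of \eqref{ends} applies. By Lemma \ref{FN}, $\rho(\lambda)$ is unitary for all such $\lambda$ provided that
$$\mathcal B_R(\varphi,\zeta):=\Big(\im p(y),\ \re\big(\tau(y)-f(p(y))\big)-2k\log R\Big)\in C^{1/2}(S^1,\R^{2n})$$
vanishes. Put $\omega(\lambda)=dZ_{y_0(0)}\big((0,\varphi)+\zeta(\lambda)\big)$.

For $\frac12<|\lambda|<2$ we have $y_*(s)=y_*(0)+O(R^{-2})$. Hence
$$R\,\Xi(y_*(s)+\xi/R)-RW-dZ_{y_0(0)}\xi\longrightarrow0$$
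uniformly, as a holomorphic function of $(\lambda,\xi)$ on $\{\frac12<|\lambda|<2,\ |\xi|<\delta\}$. Combining this with \eqref{xi} and the Cauchy estimates, we get
$$R\,\Xi(y)=RW+\omega+o(1)\quad\text{in }C^{1/2}(S^1).$$
The error is holomorphic in $(\varphi,\zeta)$, so its derivative with respect to $(\varphi,\zeta)$ also tends to zero near the origin. By \eqref{ptau}, \eqref{W} and Lemma \ref{arith}, it follows that
$$p(y)=p_*-i\omega_a+o(1),\qquad\re\tau(y)-2k\log R=f(p_*)+\re\omega_b+o(1).$$
Thus, on a fixed neighbourhood of the origin, $\mathcal B_R$ converges in $C^1$ to
$$\mathcal B_\infty(\varphi,\zeta)=\Big(-\re\omega_a,\ \re\big(\omega_b+f(p_*)-f(p_*-i\omega_a)\big)\Big).$$

We have $\mathcal B_\infty(0,0)=0$, and the differential of $\mathcal B_\infty$ at the origin is
$$(\varphi,\zeta)\longmapsto\re\big(-\omega_a,\ \omega_b+iDf(p_*)\,\omega_a\big).$$
We check that it is an isomorphism. The expression in parentheses is an invertible complex linear function of $(0,\varphi)+\zeta(\lambda)$. By Privalov's theorem on conjugate functions, the differential therefore maps $\mathcal H$ isomorphically onto the functions of mean zero.

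The differential maps $C_2(X)$ to the constants, a real space of the same dimension $2n$. Suppose that $\varphi$ is in the kernel. Then $\omega_a=i\vartheta$ with $\vartheta$ real, and \eqref{H} gives $(H-Df(p_*))\vartheta=0$. By the choice of $p_*$ we get $\vartheta=0$, and so $\varphi=0$.

By the inverse function theorem, $\mathcal B_R$ has a zero for all large $R$ in the sequence, and these zeros tend to the origin. The corresponding maps $\rho$ are $\alpha$-discs.

It remains to bound their boundary lengths from below. The boundary loop is $\FN(p,\tau+k\log s)$, where $p$ is real and close to $p_*$ and $\re(\tau+k\log s)=f(p)$. These values form a relatively compact set modulo the periods of $\FN$, and $\FN$ is an immersion. Along the loop, $\im(\tau+k\log s)$ changes by $\pm2\pi k$. So the length is at least a fixed multiple of $|k|$. By \eqref{nu}, $|k|$ is of order $R/\log R$ and tends to infinity. Theorem \ref{thm3} is proved. \qed

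\subsection{Conclusion}

If $\alpha=0$ and $|c|>1$, then \eqref{GB} cannot hold. If $\alpha\neq0$, Theorem \ref{thm3} and Proposition \ref{disc} give solutions of \eqref{norm} whose areas tend to infinity. Undoing the scaling at the start of Section \ref{prelim}, we obtain Theorem \ref{thm1}.

For Theorem \ref{thm2}, apply Theorem \ref{thm1} with $c^2-1$ replaced by $K_0+c^2$. The forms $g$ and $\alpha+cg+\bar\alpha$ then satisfy the Gauss-Codazzi equations of $M$. By the fundamental theorem of surface theory, they are induced by an immersion of $\widetilde X$ which is unique up to isometries of $M$, and hence equivariant. Different areas $A(g)$ give noncongruent immersions. \qed

\section{Appendix}

\subsection{Appendix 1: Unitary pairs of pants}

We prove Lemma \ref{FN}. Put $\mu_j=e^{ip_j}$. In a suitable unimodular basis, the vectors in \eqref{frame} are the columns $\psi_1=(1,0)$, $\psi_2=(0,1)$ and $\psi_3=(-1,-1)$. The condition $M_2\psi_3=\mu_3^{-1}M_1^{-1}\psi_3$ then forces
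$$M_1=\begin{pmatrix}\mu_1&x_1\\0&\mu_1^{-1}\end{pmatrix},\quad M_2=\begin{pmatrix}\mu_2^{-1}&0\\x_2&\mu_2\end{pmatrix},\quad x_1=\frac1{\mu_1}-\frac{\mu_3}{\mu_2},\quad x_2=\frac{\mu_1}{\mu_3}-\mu_2 .$$
For $p_j=\pi/2$ these matrices generate the quaternion group. So for nearby $p$ they generate an irreducible group, and $\FN$ takes values in $\M$. The flat bundle determines $p$ through traces, and it determines $e^{-\tau}$ up to signs through \eqref{frame}. This gives local holomorphic inverses of $\FN$.

If $p$ is real, the traces are real and $\tr[M_1,M_2]<2$. So the group preserves a Hermitian norm, which we normalize to have determinant one. Set
$$\sigma_0=\tfrac12(p_1+p_2+p_3),\qquad\sigma_j=\sigma_0-p_j .$$
The second eigenvector of $M_1$ is $\psi_1'=(x_3,1)$, where $x_3=x_1/(\mu_1^{-1}-\mu_1)$. It is orthogonal to $\psi_1$, and $|\psi_1'|=|\psi_1|^{-1}$. In the basis $(\psi_1,\psi_1')$, the off-diagonal entries of $M_2$ are $x_2$ and $x_3(\mu_2^{-1}-\mu_2-x_2x_3)$. We compute
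$$|x_2|=2\sin\sigma_1,\qquad|x_3|=\frac{\sin\sigma_2}{\sin p_1},\qquad|\mu_2^{-1}-\mu_2-x_2x_3|=\frac{2\sin\sigma_0\sin\sigma_3}{\sin p_1}.$$
In an orthonormal basis the two off-diagonal entries have the same modulus. Therefore
\begin{equation}\label{psi}
|\psi_1|^4=\frac{\sin\sigma_1\,\sin^2p_1}{\sin\sigma_0\,\sin\sigma_2\,\sin\sigma_3},
\end{equation}
and cyclically for $\psi_2$ and $\psi_3$.

Along $C_i$ the two eigenlines are orthogonal for the norms of both sides. So these norms agree exactly when $|e^{-\tau_i}|=|\psi_i^+||\psi_i^-|$. We may thus take
$$f_i=-\log|\psi_i^+|-\log|\psi_i^-|,$$
extended holomorphically by \eqref{psi}.

The entries of $Df$ are linear combinations of the cotangents of the $\sigma_j$ and $p_j$, so they are meromorphic on $\C^n$. Along $p=(\frac\pi2+it)(1,\dots,1)$, as $t\to+\infty$, all these cotangents tend to $-i$. Since $\sigma_1+2p_1-\sigma_0-\sigma_2-\sigma_3=0$, formula \eqref{psi} shows that $Df\to0$. Hence $\det(H-Df)\to\det H\neq0$. This meromorphic function is not identically zero, so it cannot vanish on an open subset of $\R^n$. \qed

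\subsection{Appendix 2: From discs to metrics}

We prove Proposition \ref{disc}. We use two factorization theorems.
\begin{enumerate}
\item[(F1)] A real analytic loop of positive Hermitian matrices of determinant one on $|\lambda|=1$ has the form $\mathsf A^*\mathsf A$, where $\mathsf A$ is holomorphic on the closed disc with values in $SL(2,\C)$. See \cite{PS}.
\item[(F2)] Let $0<\epsilon<1$. Every smooth loop $\{|\lambda|=\epsilon\}\to SL(2,\C)$ factors uniquely as $FB$, with the following properties. The factor $F$ extends holomorphically to $\epsilon<|\lambda|<1/\epsilon$ and is unitary on $|\lambda|=1$. The factor $B$ extends holomorphically to $|\lambda|<\epsilon$, and $B(0)$ is upper triangular with positive diagonal. Both factors depend smoothly on the loop. See \cite{Mc}.
\end{enumerate}

The set $\M_U$ is fixed by complex conjugation on $\M$. By Schwarz reflection, $\rho$ therefore extends holomorphically across the unit circle.

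For small $|\lambda|$ write $X_\lambda=\Omega_\lambda/\Gamma_\lambda$. By the Ahlfors-Bers theorem there are equivariant diffeomorphisms $z_\lambda:\mathbb H\to\Omega_\lambda$, smooth in $(z,\lambda)$ and holomorphic in $\lambda$, with $z_0(z)=z$. For $\lambda\neq0$ let $Y(z,\lambda)\in SL(2,\C)$ solve
$$dY=Y\begin{pmatrix}0&\lambda^{-1}\\ \alpha_\lambda(z_\lambda)&0\end{pmatrix}dz_\lambda,$$
with $Y=I$ at a base point. Its rows are $(\lambda\psi',\psi)$, where $\psi''=\lambda^{-1}\alpha_\lambda\psi$. Consequently, for $\gamma\in\Gamma$,
$$Y(\gamma z)=\sigma_\lambda(\gamma)\,Y(z)\,J_\gamma(z),\qquad J_\gamma=\begin{pmatrix}(\gamma_\lambda')^{-1/2}&0\\ \lambda\,(\gamma'_\lambda)^{-1}\big((\gamma_\lambda')^{1/2}\big)'&(\gamma_\lambda')^{1/2}\end{pmatrix}.$$
Here $\gamma_\lambda\in\Gamma_\lambda$ corresponds to $\gamma$, its derivatives are evaluated at $z_\lambda$, and $\sigma_\lambda$ is a representation in the class $\rho(\lambda)$. The matrix $J_\gamma$ is holomorphic at $\lambda=0$ and is diagonal there.

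Irreducible representations form a holomorphic principal $PSL(2,\C)$-bundle over $\M$. Pull it back by $\rho$, and extend it over $\lambda=0$ by declaring $\sigma_\lambda$ to be a holomorphic section. A holomorphic principal bundle over a disc is trivial \cite{Gr}. We obtain a holomorphic family of representations $\rho_\lambda$ in the classes $\rho(\lambda)$, for $0<|\lambda|\leq1$. Near $0$ it satisfies $\rho_\lambda=G(\lambda)\sigma_\lambda G(\lambda)^{-1}$, where $G$ is holomorphic at $0$ with values in $SL(2,\C)$.

For $|\lambda|=1$, $\rho_\lambda$ preserves a unique positive Hermitian form of determinant one, which is real analytic in $\lambda$. After conjugating by the factor $\mathsf A$ of (F1), we may assume that $\rho_\lambda$ is unitary for $|\lambda|=1$. By reflection it then extends to all $\lambda\neq0$.

Now factor $GY=FB$ by (F2) on a small circle. Define $r(z)>0$ by $B(z,0)_{11}=r^{1/2}$. Let $u_\gamma(z)$ be the unitary part of the diagonal matrix $J_\gamma(z,0)$. The uniqueness in (F2) gives
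\begin{equation}\label{equiv}
F(\gamma z)=\rho_\lambda(\gamma)F(z)u_\gamma(z),\qquad B(\gamma z)=u_\gamma(z)^{-1}B(z)J_\gamma(z).
\end{equation}
In particular $r(\gamma z)|\gamma'(z)|=r(z)$. So $g=r^2|dz|^2$ is a smooth metric on $X$.

The form
$$F^{-1}dF=B\,(Y^{-1}dY)\,B^{-1}-dB\,B^{-1}$$
extends to the punctured unit disc, with a simple pole at $0$. It is skew-Hermitian on $|\lambda|=1$, so it involves only the powers $\lambda^{-1},1,\lambda$. Since $B(z,0)$ is upper triangular, the only nonzero entry of the residue is $r\,dz$, in position $(1,2)$. For the same reason, the $(2,1)$ entry of the constant term is $\alpha(z)r^{-1}dz$. Hence
\begin{equation}\label{lax}
F^{-1}dF=\begin{pmatrix}\theta&\lambda^{-1}r\,dz-\overline{\alpha(z)}\,r^{-1}d\bar z\\ \alpha(z)\,r^{-1}dz-\lambda r\,d\bar z&-\theta\end{pmatrix}
\end{equation}
for an imaginary 1-form $\theta$. In the Maurer-Cartan equation, the coefficient of $\lambda^{-1}$ gives $\theta=\frac12(\partial-\bar\partial)\log r$. The $(1,1)$ entry then gives \eqref{norm}.

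Finally, let $\lambda=e^{it}$. By \eqref{equiv}, $\tr\rho_\lambda(\gamma)=\tr\big(F(z)^{-1}F(\gamma z)u_\gamma(z)^{-1}\big)$. Here $F(z)^{-1}F(\gamma z)$ is the unitary parallel transport of \eqref{lax} along any path from $z$ to $\gamma z$. The $t$-derivative of \eqref{lax} has operator norm $r|dz|$. Therefore $|\partial_t\tr\rho_\lambda(\gamma)|$ is at most twice the $g$-length of any closed curve freely homotopic to $\gamma$.

We average over a fixed family of such curves which sweeps out an immersed annulus. The Cauchy-Schwarz inequality gives $|\partial_t\tr\rho_\lambda(\gamma)|\leq C_\gamma\sqrt{A(g)}$. Applying this to the traces which embed $\M$, we obtain the bound on the length. \qed

\subsection{Appendix 3: The monodromy of the pencil}

We prove Lemma \ref{twist}. The vectors $v\in\Lambda_0$ for which the required section exists form a subgroup $\Lambda'$.

\medskip
\noindent\underline{\textbf{Claim 1:}} If $v\in\Lambda_0$ and $T$ is the monodromy of $\Lambda_s$ along a loop in $\C\setminus\D$ based at $0$, then $Tv-v\in\Lambda'$.

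\smallskip
We may take the loop to be immersed, to meet $0$ only at its ends, and to leave and return along two distinct rays. Thicken it to a thin immersed band which tapers to two disjoint sectors at $0$. Let $\phi$ be a smooth function on the band which equals $0$ near one edge and $1$ near the other. Transport $v$ along the band, and consider $2\pi i\phi v$, summed over the sheets where the band overlaps itself. Extended by zero, this is a smooth section $\kappa$ of $V_s/2\pi i\Lambda_s$ over $\C\setminus(\D\cup\{0\})$. It vanishes near $\D$ and near $\infty$.

A small circle about $0$ crosses the two ends of the band in opposite senses. So, for one choice of sign, $\kappa\pm(Tv-v)\log s$ lifts to a smooth $V_0$-valued function on a punctured disc. Subtracting a cutoff of this function from $\kappa$ proves the claim.

\medskip
\noindent\underline{\textbf{Claim 2:}} An odd real homology class $\gamma$ which is invariant under all the monodromies is zero.

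\smallskip
For $\varphi\in C_2(X)$ the function
$$I(s)=\int_\gamma\frac{\varphi}{\sqrt{q_0+s\alpha}}$$
is single-valued and holomorphic on $\C\setminus\D$. Near $s_*\in\D$ write $q_0+s\alpha=q_*+tq'$, with $t=s-s_*$ and $q'=\alpha$. Near $\infty$ write $s^{-1}(q_0+s\alpha)=q_*+tq'$, with $t=1/s$, $q_*=\alpha$ and $q'=q_0$. By Lemma \ref{strebel}, in both cases $q'$ does not vanish at the zeros of $q_*$. So near a zero of $q_*$ of order $m$ there is a coordinate in which $q_*+tq'=(z^m+t)q'$.

Let $t\to0$ with bounded argument. We can represent $\gamma$ by a cycle whose projection is fixed outside these coordinate discs. Inside each disc the projection consists of boundedly many pieces of two kinds. The first are radial segments in $|z|\geq2|t|^{1/m}$. The second are arcs of length $O(|t|^{1/m})$ on which $|z^m+t|$ is bounded below by a fixed multiple of $|t|$. Each disc thus contributes
$$O\big(|t|^{1/m-1/2}+|\log|t||\big)=o(|t|^{-1/2})$$
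to $\int_\gamma\varphi/\sqrt{q_*+tq'}$.

It follows that the singularities of $I$ at $\D$ are removable, and that $I(s)\to0$ as $s\to\infty$. By Liouville's theorem $I\equiv0$. So $\gamma$ annihilates all odd holomorphic forms. Being real, it also annihilates their conjugates, and hence $\gamma=0$.

\medskip
By Claim 1, a real linear functional which vanishes on $\Lambda'$ is invariant under the monodromy. By Claim 2 it is zero. Therefore $\Lambda'$ has finite index in $\Lambda_0$. \qed

\end{document}
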